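\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{keylemma}[thm]{Key Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\title[Tails for approximate automata]{Rapidly decaying tails for approximate quantum cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L60; Secondary 81R15, 82C10}
\keywords{Quantum cellular automaton, near inclusion, Lieb--Robinson bound, almost commuting algebras}

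\begin{document}

\begin{abstract}
The dynamics of a quantum spin system usually keeps each one-site observable in a bounded region only up to a small error. Ranard, Walter and Witteveen showed that in one dimension such an approximate quantum cellular automaton is close to a strict one, so that the two kinds of dynamics have the same classification.

Here we consider all dimensions. We show that an approximate automaton with error $\e$, about whose decay nothing is assumed, is within $O(\e)$ on one-site observables of an automorphism with stretched-exponential tails. That automorphism is unique up to a quasi-local Hamiltonian evolution. The constants depend on neither the volume nor the on-site dimensions. It follows that the classification of approximately local automorphisms over $\bZ^d$ does not depend on the rate of decay. We do not remove the tails altogether.
\end{abstract}

\maketitle
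\tableofcontents

\section{Introduction}

A quantum cellular automaton (QCA) is an automorphism of the observable algebra of a spin system that enlarges supports by a bounded amount. In one dimension these are classified by the index of Gross, Nesme, Vogts and Werner \cite{GNVW}. In two dimensions they are built from circuits and shifts \cite{FH}, and in higher dimensions the theory is much richer \cite{HFH}.

Physical dynamics, however, is local only approximately. The problem of extending the theory to that case was raised in \cite{GNVW}, and Hastings \cite{Has} asked whether approximately local automorphisms can be approximated by QCAs. Several notions of approximate locality are in use. A strong one, common in the study of phases of matter \cite{KSY}, requires the errors (the ``tails'') to decay faster than every power of the distance. A weaker one only requires them to tend to zero \cite{RWW1}. The weakest, that of an $\e$-QCA \cite{RWW2}, requires only that the image of each site lie within $\e$ of a fixed neighborhood of that site. One would like to know whether the weak notions admit new kinds of dynamics, or allow paths between kinds that the strong notion keeps apart.

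In one dimension Ranard, Walter and Witteveen showed that neither happens. They treated the line in \cite{RWW1}. Very recently they treated finite circles and intervals \cite{RWW2}, using Kitaev's theorem on approximate C*-algebras \cite{Kit}. In both papers the automorphism is rounded to a strict QCA by means of the left-moving and right-moving algebras of \cite{GNVW}, which are special to one dimension. In general, as explained in section 2.2 of \cite{RWW2}, the evident constructions give either a strictly local map that is only approximately multiplicative, or a homomorphism whose locality has not improved.

In the present paper we show that in every dimension the weak notions reduce to the strong one. Here is an informal statement.

\begin{thm}[Imprecise version of Theorems \ref{main} and \ref{class}]
Let $\alpha$ be an $\e$-QCA of range $r$ on a $d$-dimensional lattice, finite or infinite, with $\e$ below a threshold depending only on $d$ and $r$. Then there is an automorphism $\beta$ that agrees with $\alpha$ up to $C\e$ on one-site observables, and whose tails at distance $5^kr$ are at most $(C\e)^{2^k}$ for every $k$. Any two such automorphisms differ by a quasi-local Hamiltonian evolution. Consequently every automorphism over $\bZ^d$ whose tails on blocks tend to zero, however slowly, has a well-defined class among the rapidly decaying automorphisms modulo such evolutions, and this class is constant along paths.
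\end{thm}

The approach is to keep only local data, namely one homomorphism for each site. These homomorphisms almost commute. An ordered average makes their commutators quadratically smaller, at the price of multiplying the range by $5$, and we iterate. Quadratic improvement by averaging goes back to Grove, Karcher and Ruh \cite{GKR} and Kazhdan \cite{Kaz}, and iterations of this type are familiar for spin systems from \cite{BHM}. Almost commuting qubits were separated in \cite{CRSV}, with an error that grows with their number. The main new point here is that, up to second order, the average can be cut off at a bounded multiple of the range. This is what makes the estimates independent of the volume.

Our results fall short of the one-dimensional ones in one respect. We do not decide whether, for $d\ge2$, the automorphism $\beta$ can be taken to be a strict QCA. We obtain this only when $\alpha$ can be joined to a strict QCA (Corollary \ref{strict}). Nor do we claim that our rate of decay is optimal.

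\section{Spin systems and near inclusions}

Let $\Omega$ be a countable metric space in which distinct points are at distance at least $1$. We assume that each closed ball $B(x,2R)$ can be covered by $D=2^\nu$ balls of radius $R$. This includes $\bZ^d$, its subsets, and the discrete $d$-dimensional tori, with $D$ depending only on $d$. Covering by balls of radius less than $1/2$, we find that
\begin{equation}\label{growth}
|B(x,R)|\le(4R)^\nu\qquad(R\ge1).
\end{equation}
We fix a total order on $\Omega$.

To each $x\in\Omega$ we attach a full matrix algebra $\cA_x$, of any size. For $X\subseteq\Omega$ we let $\cA_X$ be the C*-tensor product of the $\cA_x$ for $x\in X$, and we set $\cA=\cA_\Omega$. For finite $X$ we let $G_X$ be the product of the unitary groups of the $\cA_x$ for $x\in X$. Its image spans $\cA_X$. All integrals over compact groups are for normalized Haar measure. The normalized partial trace $E_Y:\cA\to\cA_Y$ is the pointwise limit of the averages of conjugations by $G_F$, as the finite set $F$ increases to $\Omega\setminus Y$. ``Homomorphism'' always means unital $*$-homomorphism.

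For a subalgebra $\cB$ of $\cA$ we write $\cB\subset_t\cA_Y$ if each $b\in\cB$ is within $t\|b\|$ of an element of $\cA_Y$. In that case $\|b-E_Yb\|\le2t\|b\|$. For endomorphisms of $\cA$ we set, as in \cite{RWW2},
\[
\dist(\alpha,\beta)=\sup\{\|\alpha(a)-\beta(a)\|: x\in\Omega,\ a\in\cA_x,\ \|a\|\le1\}.
\]
If $\beta$ is an automorphism then $\dist(\beta^{-1}\alpha,\id)=\dist(\alpha,\beta)$.

\begin{defn}
Let $r\ge1$. An endomorphism $\alpha$ of $\cA$ is \emph{$(\e,r)$-local} if $\alpha(\cA_x)\subset_\e\cA_{B(x,r)}$ for all $x$. An \emph{$(\e,r)$-QCA} is an automorphism $\alpha$ such that $\alpha$ and $\alpha^{-1}$ are $(\e,r)$-local. It is \emph{strict} if $\e=0$. An endomorphism $\beta$ has \emph{$\delta$-tails at range $r$} if
\[
\beta(\cA_x)\subset_{\delta^{2^k}}\cA_{B(x,5^kr)}\qquad\text{for all }x\in\Omega\text{ and }k\ge0 .
\]
\end{defn}

For $\delta<1$ the last condition gives decay of order $\exp(-cR^\theta)$ at distance $R$, where $\theta=\log2/\log5$.

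\begin{notation}
The letter $C$ denotes constants, not always the same, that depend only on $D$ and $r$. A number is \emph{small} if it is below a positive threshold that depends only on $D$ and $r$.
\end{notation}

The next lemma is known in slightly different forms \cite{RWW1,RWW2}.

\begin{lem}\label{sites}
Let $X$ be finite, and let $\phi,\phi':\cA_X\to\cA$ be homomorphisms.
\begin{enumerate}
\item[a)] If $\|(\phi-\phi')|_{\cA_x}\|\le t$ for all $x\in X$, then $\|\phi-\phi'\|\le2|X|t$.
\item[b)] If $\phi(\cA_x)\subset_t\cA_Y$ for all $x\in X$, then $\|\phi-E_Y\phi\|\le4|X|t$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $z=\int_{G_X}\phi'(g)\phi(g)^*dg$. Then $\|z-1\|\le|X|t$, and $\phi'(a)z=z\phi(a)$ for all $a\in\cA_X$. Thus
\[
\phi'(a)-\phi(a)=\phi'(a)(1-z)+(z-1)\phi(a),
\]
which gives a). For b), apply a), with $2t$ in place of $t$, to $\phi'=\Ad(w)\phi$, where $w\in G_F$ and $F$ is disjoint from $Y$. Then average over $w$ and let $F$ increase.
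\end{proof}

We will also use two numerical facts. Let $K,M\ge1$. By induction,
\begin{equation}\label{recur}
\eta_{k+1}=KM^k\eta_k^2\ \text{ for all }k\quad\Longrightarrow\quad KM^{k+1}\eta_k=(KM\eta_0)^{2^k}.
\end{equation}
Since $KM^j\le(KM)^{2^j}$, we also have
\begin{equation}\label{sum}
\sum_{j\ge k}KM^j\delta^{2^j}\le(2KM\delta)^{2^k}\qquad\text{if }KM\delta\le1/2 .
\end{equation}

\section{The core calculation}

Let a finite-dimensional C*-algebra $\cB_x$ be given for each $x\in\Omega$. By a \emph{family of range $\rho$} we mean a collection of homomorphisms $\phi_x:\cB_x\to\cA_{B(x,\rho)}$. Its \emph{defect} is the supremum of $\|[\phi_x(a),\phi_y(b)]\|$ over all $x\ne y$ and all contractions $a\in\cB_x$ and $b\in\cB_y$.

\begin{keylemma}\label{key}
Let $\{\phi_x\}$ be a family of range $\rho\ge1$ and defect at most $\eta$. Set $N=(56\rho)^\nu$, and suppose that $N\eta\le1/6$. Then there is a family $\{\phi'_x\}$ of range $5\rho$ and defect at most $104N^3\eta^2$ such that $\|\phi'_x-\phi_x\|\le5N\eta$ for all $x$.
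\end{keylemma}

\begin{proof}
Let $u_y=\phi_y(g_y)$, where the $g_y$ are independent Haar-distributed unitaries in the algebras $\cB_y$. For a finite set $S\subseteq\Omega$ let $w_S$ be the product of the $u_y$ for $y\in S$, written from left to right in increasing order. Set
\[
\Theta_S(a)=\bE(w_Saw_S^*).
\]
By \eqref{growth}, a ball of radius $14\rho$ has at most $N$ points.

We first obtain two estimates. Let $a$ be the image under $\phi_x$ of a contraction, and let $S$ be a set with $x\notin S$ and $|S|\le N$. Write $S_{<y}=\{z\in S:z<y\}$. By telescoping,
\begin{equation}\label{tele}
w_Saw_S^*-a=\sum_{y\in S}w_{S_{<y}}\,k_y\,w_{S_{<y}}^*,\qquad k_y=u_yau_y^*-a .
\end{equation}
Since $\|k_y\|\le\eta$, we obtain
\begin{equation}\label{first}
\|w_Saw_S^*-a\|\le N\eta .
\end{equation}
Now let $S'=S\cap B(x,4\rho)$ and $S''=S\setminus S'$. We claim that
\begin{equation}\label{cut}
\|\Theta_S(a)-\Theta_{S'}(a)\|\le N^3\eta^2 .
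\end{equation}
Indeed, $k_y=0$ unless $d(x,y)\le2\rho$. In that case $y\in S'$ and $k_y\in\cA_{B(x,3\rho)}$, so that $k_y$ commutes with $u_z$ for every $z\in S''$. We can move the factors indexed by $S''$ to the right by at most $N^2/2$ transpositions, each of which costs at most $\eta$. Thus
\[
\|w_{S_{<y}}-w_{S'_{<y}}w_{S''_{<y}}\|\le N^2\eta/2 .
\]
Consequently the $y$-th term of \eqref{tele} changes by at most $N^2\eta^2$ when $S$ is replaced by $S'$. Summing over $y$ and taking expectations, we obtain \eqref{cut}.

We also need a covariance bound. Suppose that $X$ and $Y$ are random operators that always lie within $s$ of fixed operators $a$ and $b$. The expression $\bE(XY)-\bE X\,\bE Y$ is unchanged when we subtract $a$ from $X$ and $b$ from $Y$, and so
\begin{equation}\label{cov}
\|\bE(XY)-\bE X\,\bE Y\|\le2s^2 .
\end{equation}

Now set
\[
S_x=\{y\in B(x,4\rho):y<x\},\qquad\psi_x=\Theta_{S_x}\circ\phi_x .
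\]
The map $\psi_x$ is unital and completely positive, with values in $\cA_{B(x,5\rho)}$. By \eqref{first} it is within $N\eta$ of $\phi_x$. By \eqref{first} and \eqref{cov},
\[
\|1-\psi_x(g)^*\psi_x(g)\|\le2N^2\eta^2\le1/16
\]
for each unitary $g\in\cB_x$. Lemma \ref{mult} of the Appendix therefore gives a homomorphism $\phi'_x:\cB_x\to\cA_{B(x,5\rho)}$ with
\[
\|\phi_x'-\psi_x\|\le24N^2\eta^2\le4N\eta .
\]
In particular $\|\phi'_x-\phi_x\|\le5N\eta$.

It remains to estimate the defect. Let $y<x$. We may assume that $d(x,y)\le10\rho$, since otherwise the two supports are disjoint. Take contractions $a_0\in\cB_x$ and $b_0\in\cB_y$, and set $a=\phi_x(a_0)$ and $b=\phi_y(b_0)$. Let
\[
S=S_x\cup S_y\cup\{y\},\qquad S^-=S_{<y},\qquad S^+=S\setminus S^- .
\]
Then $S\subseteq B(x,14\rho)$, and every point of $S$ precedes $x$. It follows that $S\cap B(x,4\rho)=S_x$, and similarly that $S^-\cap B(y,4\rho)=S_y$. By \eqref{cut},
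\begin{equation}\label{compare}
\|\psi_x(a_0)-\Theta_S(a)\|\le N^3\eta^2,\qquad\|\psi_y(b_0)-\Theta_{S^-}(b)\|\le N^3\eta^2 .
\end{equation}
The least point of $S^+$ is $y$. So the outermost average in $c=\Theta_{S^+}(a)$ is over the unitary group of $\cB_y$, and hence $c$ commutes exactly with $b$. The random operators
\[
X=w_{S^-}\,c\,w_{S^-}^*,\qquad Y=w_{S^-}\,b\,w_{S^-}^*
\]
therefore commute. Their expectations are $\Theta_S(a)$ and $\Theta_{S^-}(b)$. By \eqref{first}, $Y$ is within $N\eta$ of $b$. Likewise $X$ is within $N\eta$ of $a$, because it is a conditional expectation of $w_Saw_S^*$. Applying \eqref{cov} to $XY$ and to $YX$, we find that
\[
\|[\bE X,\bE Y]\|\le4N^2\eta^2 .
\]
With \eqref{compare} this gives $\|[\psi_x(a_0),\psi_y(b_0)]\|\le8N^3\eta^2$. Replacing $\psi_x,\psi_y$ by $\phi'_x,\phi'_y$ adds at most $96N^2\eta^2$, and so the defect is at most $104N^3\eta^2$.
\end{proof}

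\section{Commuting families}

We now iterate the Key Lemma. The errors decrease doubly exponentially, while the volumes grow only exponentially.

\begin{thm}\label{family}
Let $\{\phi_x\}$ be a family of range $r$ whose defect is at most a small number $\eta$. Then there are homomorphisms $\beta_x:\cB_x\to\cA$ with mutually commuting ranges such that, for all $x$ and all $k\ge0$,
\[
\|\beta_x-\phi_x\|\le C\eta,\qquad\beta_x(\cB_x)\subset_{(C\eta)^{2^k}}\cA_{B(x,5^kr)} .
\]
\end{thm}

\begin{proof}
Set $N_k=(56\cdot5^kr)^\nu$, $\eta_0=\eta$ and $\eta_{k+1}=104N_k^3\eta_k^2$. Apply \eqref{recur} with $K=104N_0^3$ and $M=5^{3\nu}$, and write $\zeta=KM\eta$. We obtain $5N_k\eta_k\le\zeta^{2^k}$.

Assume that $\zeta\le1/2$. Then Key Lemma \ref{key} applies at every stage. Starting from $\phi^0_x=\phi_x$, it gives families $\{\phi^k_x\}$ of range $5^kr$ and defect at most $\eta_k$, with $\|\phi^{k+1}_x-\phi^k_x\|\le\zeta^{2^k}$. So $\phi_x^k$ converges to a homomorphism $\beta_x$, and by \eqref{sum}
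\[
\|\beta_x-\phi^k_x\|\le(2\zeta)^{2^k}.
\]
Since $\eta_k\to0$, the ranges of the $\beta_x$ commute.
\end{proof}

The case $\cB_x=\mathbb C^2$ concerns Hamiltonians made of almost commuting projections.

\begin{cor}
Let $p_x\in\cA_{B(x,r)}$ be projections with $\|[p_x,p_y]\|\le\eta$ for all $x$ and $y$, where $\eta$ is small. Then there are commuting projections $q_x\in\cA$ such that $\|q_x-p_x\|\le C\eta$, and such that $q_x$ is within $(C\eta)^{2^k}$ of $\cA_{B(x,5^kr)}$ for every $k$.
\end{cor}

\begin{proof}
The corresponding family has defect at most $4\eta$.
\end{proof}

\section{Surjectivity and inverses}

When $\cB_x=\cA_x$, the maps $\beta_x$ combine to give an endomorphism of $\cA$. We need a criterion for it to be an automorphism.

\begin{prop}\label{inverse}
Let $\beta$ be an endomorphism with $\delta$-tails at range $r$, where $\delta$ is small. Suppose that only the scalars commute with $\beta(\cA)$. Then $\beta$ is an automorphism, and $\beta^{-1}$ has $C\delta$-tails at range $r$.
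\end{prop}

\begin{proof}
Let $T_y$ be the average of the conjugations by $\beta(g)$ for $g\in G_{\{y\}}$. The $T_y$ are commuting contractions. Let $a\in\cA_x$ be a contraction. If $d(x,y)>5^jr$ then $\|T_ya-a\|\le2\delta^{2^j}$. So for $X=B(x,5^kr)$ we have, by \eqref{growth} and \eqref{sum},
\[
\sum_{y\notin X}\|T_ya-a\|\le\sum_{j\ge k}2(4\cdot5^{j+1}r)^\nu\delta^{2^j}\le(C\delta)^{2^k}.
\]
It follows that $(\prod_{y\in F}T_y)a$ converges as the finite set $F$ increases to $\Omega\setminus X$. The limit $a'$ is within $(C\delta)^{2^k}$ of $a$, and it commutes with $\beta(\cA_{\Omega\setminus X})$.

Let $\{e_{ij}\}$ be matrix units for $\cA_X$. Then $a'=\sum_{i,j}\beta(e_{ij})c_{ij}$, where
\[
c_{ij}=\sum_l\beta(e_{li})\,a'\,\beta(e_{jl}).
\]
Each $c_{ij}$ commutes with both $\beta(\cA_X)$ and $\beta(\cA_{\Omega\setminus X})$, and so is a scalar. Hence $a'\in\beta(\cA_X)$. Letting $k\to\infty$, we see that the closed subalgebra $\beta(\cA)$ contains every $\cA_x$, so that $\beta$ is onto. The estimate for $\|a-a'\|$ is then the required bound for $\beta^{-1}$.
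\end{proof}

\begin{prop}\label{commutant}
Let $\alpha$ be an automorphism such that $\alpha^{-1}$ is $(\delta,r)$-local, where $\delta$ is small. Let $\beta$ be an endomorphism with $\delta$-tails at range $r$, and suppose that $\dist(\alpha,\beta)\le\delta$. Then only the scalars commute with $\beta(\cA)$.
\end{prop}

\begin{proof}
Let $c$ commute with $\beta(\cA)$, and set
\[
\lambda=\sup\{\|[c,u]\|:y\in\Omega,\ u\in G_{\{y\}}\}\le2\|c\| .
\]
For finite $Y$ we have $\|c-E_{\Omega\setminus Y}c\|\le|Y|\lambda$. Consequently
\begin{equation}\label{lip}
\|[c,v]\|\le2|Y|\lambda\|v\|\qquad(v\in\cA_Y).
\end{equation}

Let $u\in G_{\{x\}}$ and $X=B(x,r)$. Choose $b\in\cA_X$ with $\|\alpha^{-1}(u)-b\|\le\delta$, and set $v=u-\beta(b)$. By Lemma \ref{sites}a we have $\|v\|\le C\delta$. Set $Y_j=B(x,r+5^jr)$. By Lemma \ref{sites}b we have $\|v-E_{Y_j}v\|\le C\delta^{2^j}$. Thus $v=\sum_{j\ge0}v_j$, where $v_0=E_{Y_0}v$ and $v_j=E_{Y_j}v-E_{Y_{j-1}}v$, and where
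\[
v_j\in\cA_{Y_j},\qquad\|v_0\|\le C\delta,\qquad\|v_j\|\le C\delta^{2^{j-1}}\quad(j\ge1).
\]
Since $[c,u]=[c,v]$, it follows from \eqref{lip}, \eqref{growth} and \eqref{sum} that $\|[c,u]\|\le C\delta\lambda$. Hence $\lambda\le C\delta\lambda$, and so $\lambda=0$ when $\delta$ is small. Then $c$ is central, and thus a scalar.
\end{proof}

\section{Circuits and Hamiltonian paths}

We turn to uniqueness. By an \emph{interaction} $H$ we mean a collection of continuous self-adjoint functions $h_Z:[0,1]\to\cA_Z$, indexed by the finite sets $Z\subseteq\Omega$, such that for every $m\ge0$
\[
|H|_m=\sup_{t,\,x}\sum_{Z\ni x}\|h_Z(t)\|(1+\diam Z)^m<\infty .
\]

\begin{defn}
An automorphism $\gamma$ is an \emph{evolution}, generated by $H$, if there is a pointwise continuous path of automorphisms $\tau_t$ with $\tau_1=\gamma$ such that
\[
\tau_t(a)=a+\int_0^t\tau_s\Big(i\sum_Z[h_Z(s),a]\Big)\,ds
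\]
for every $a$ of finite support. We write $\beta\sim\beta'$ if $\beta^{-1}\beta'$ is an evolution.
\end{defn}

Paths can be reversed and concatenated, after a change of time that makes $H$ vanish at the endpoints. So $\sim$ is an equivalence relation. When $\Omega$ is finite, the content of our statements lies in the bounds on $|H|_m$.

A \emph{layer} is conjugation by a (possibly infinite) product of unitaries, called gates, whose supports are disjoint and of bounded diameter. A \emph{circuit} is a finite composition of layers. In this section $P=D^4$.

\begin{lem}\label{circuit}
Let $\rho\ge1$, and set $N=(4(4P+3)\rho)^\nu$. Let $\gamma$ be an $(\eta^2,\rho)$-local automorphism with $\dist(\gamma,\id)\le\eta$. Then there is a circuit $V$ with $P$ layers such that
\[
\dist(\gamma,V)\le9N^2\eta^2 .
\]
Each gate has the form $e^{ih}$, where $h$ is self-adjoint, has norm at most $N\eta$, and is supported in a ball of radius $2\rho$.
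\end{lem}

\begin{proof}
For $g\in G_{\{y\}}$ set $v_y(g)=\gamma(g)g^*$, and let
\[
m_y=\int(v_y(g)-1)\,dg .
\]
Then $\|m_y\|\le\eta$ and $\|m_y-E_{B(y,\rho)}m_y\|\le2\eta^2$. Any unitary $v$ satisfies $(v-1)+(v-1)^*=-(v-1)^*(v-1)$, and so $\|m_y+m_y^*\|\le\eta^2$. Define
\[
W_y=\{z\in B(y,\rho):z\ge y\},\qquad h_y=\frac1{2i}E_{W_y}(m_y-m_y^*).
\]
Then $h_y$ is self-adjoint, $\|h_y\|\le\eta$, and $\|ih_y-E_{W_y}m_y\|\le\eta^2/2$.

Let $a\in\cA_x$ be a contraction. Set $X=B(x,2\rho)$ and $z=\int_{G_X}\gamma(g)g^*dg$. As in Lemma \ref{sites} we have $\gamma(a)z=za$ and $\|z-1\|\le N\eta$. Therefore
\[
\|\gamma(a)-a-[z-1,a]\|=\|(\gamma(a)-a)(z-1)\|\le N\eta^2 .
\]
For $g=(g_y)\in G_X$ let $g_{<y}$ be the product of the $g_{y'}$ with $y'<y$. Then $\gamma(g)g^*$ is the product, in increasing order, of the unitaries $g_{<y}v_y(g_y)g_{<y}^*$, each of which is within $\eta$ of $1$. Expanding to first order and integrating, we obtain
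\[
\Big\|z-1-\sum_{y\in X}E_{\Omega\setminus X_{<y}}m_y\Big\|\le N^2\eta^2/2 .
\]
The $y$-th summand is within $2\eta^2$ of $E_{\Omega\setminus X_{<y}}E_{B(y,\rho)}m_y$. This operator commutes with $a$ if $d(x,y)>\rho$. If $d(x,y)\le\rho$ then $B(y,\rho)\subseteq X$, and the operator equals $E_{W_y}m_y$. Collecting the errors, we find that
\begin{equation}\label{linear}
\Big\|\gamma(a)-a-i\sum_y[h_y,a]\Big\|\le7N^2\eta^2 .
\end{equation}

Choose a maximal subset of $\Omega$ whose points, which we call centers, are at mutual distance at least $\rho$. Assign each point of $\Omega$ to a center within distance $\rho$. For a center $p$, let $h^p$ be the sum of the $h_y$ assigned to it. Then $h^p\in\cA_{B(p,2\rho)}$ and $\|h^p\|\le N\eta$. A ball of radius $4\rho$ contains at most $P$ centers. So we can color the centers with $P$ colors in such a way that centers of one color are more than $4\rho$ apart. The gates $e^{ih^p}$ of each color form a layer, and we let $V$ be the composition of these layers.

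Each layer enlarges supports by at most $4\rho$. So $V(a)$ is the conjugate of $a$ by a finite product of gates that involve only those $h_y$ with $y\in B(x,(4P+3)\rho)$. The norms of their generators sum to at most $N\eta$. Multiply all these generators by a real parameter and apply Taylor's formula. This gives
\[
\Big\|V(a)-a-i\sum_y[h_y,a]\Big\|\le2N^2\eta^2 ,
\]
and \eqref{linear} completes the proof.
\end{proof}

\begin{prop}\label{path}
Let $\gamma$ be an automorphism with $\delta$-tails at range $r$ and with $\dist(\gamma,\id)\le\delta$, where $\delta$ is small. Then $\gamma$ is a limit of circuits for $\dist$. It is also an evolution, generated by an interaction that vanishes at $t=0$ and $t=1$ and satisfies $|H|_m\le C_m\delta$. Here $C_m$ depends only on $D$, $r$ and $m$.
\end{prop}

\begin{proof}
Set $L=8P+10$ and $\rho_k=5rL^k$, and let $N_k$ be the constant of Lemma \ref{circuit} for $\rho=\rho_k$. Set $\eta_0=\delta$ and $\eta_{k+1}=9N_k^2\eta_k^2$. Then $\eta_k\ge\delta^{2^k}$, and by \eqref{recur} we have $N_k\eta_k\le(C\delta)^{2^k}$.

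We construct circuits $V_0,V_1,\dots$ such that
\[
\gamma_k=(V_0\cdots V_{k-1})^{-1}\gamma\quad\text{satisfies}\quad\dist(\gamma_k,\id)\le\eta_k .
\]
Suppose that this has been done up to stage $k$. The circuit $V_j^{-1}$ enlarges supports by at most $4P\rho_j$, and the choice of $L$ gives
\[
5^{k+1}r+4P\sum_{j<k}\rho_j\le\rho_k .
\]
Since $\gamma$ is $(\delta^{2^{k+1}},5^{k+1}r)$-local, it follows that $\gamma_k$ is $(\eta_k^2,\rho_k)$-local. Lemma \ref{circuit}, applied to $\gamma_k$, now supplies $V_k$. Thus $\dist(\gamma,V_0\cdots V_{k-1})\le\eta_k$, which tends to $0$.

Divide the interval $[1-2^{-k},1-2^{-k-1}]$ into $P$ equal parts. During each part we run one layer of $V_k$. That is, we use the generators of its gates, multiplied by a continuous function of time that has integral $1$, vanishes at the ends of the part, and is bounded by $2^{k+2}P$. At each moment the active terms have disjoint supports of diameter at most $4\rho_k$,and norms at most $2^{k+2}PN_k\eta_k\le(C\delta)^{2^k}$. Hence
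\[
|H|_m\le\sup_k\,(C\delta)^{2^k}(1+20rL^k)^m\le C_m\delta .
\]
The terms also tend to $0$ as $t\to1$. The resulting path $\tau_t$, for $t<1$, equals $V_0\cdots V_{k-1}$ at time $1-2^{-k}$. For $a$ of finite support, $\tau_t(a)$ is Lipschitz in $t$ because $|H|_0<\infty$. So $\tau_t(a)\to\gamma(a)$ as $t\to1$, and we can set $\tau_1=\gamma$.
\end{proof}

\section{The main theorem and its proof}

We can now combine existence and uniqueness.

\begin{thm}\label{main}
Let $D$ and $r$ be given. There are constants $\e_0>0$ and $C_0\ge1$ such that the following holds for every $\Omega$ with doubling constant $D$, every choice of the algebras $\cA_x$, and every $\e\in[0,\e_0]$.
\begin{enumerate}
\item[a)] For every $(\e,r)$-QCA $\alpha$ there is an automorphism $\beta$ of $\cA$ such that
\[
\dist(\alpha,\beta)\le C_0\e ,
\]
and such that $\beta$ and $\beta^{-1}$ have $C_0\e$-tails at range $r$. We call any such $\beta$ an \emph{$\e$-rounding} of $\alpha$. If $\Omega$ is finite, no hypothesis on $\alpha^{-1}$ is needed.
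\item[b)] Let $\beta$ and $\beta'$ be $\e$-roundings of $(\e,r)$-QCAs $\alpha$ and $\alpha'$, and suppose that $\dist(\alpha,\alpha')\le\e$. Then $\beta\sim\beta'$. More precisely, $\beta^{-1}\beta'$ satisfies the conclusions of Proposition \ref{path}, with $|H|_m\le C_m\e$.
\end{enumerate}
\end{thm}

\begin{proof}
a) The map $\psi_x=E_{B(x,r)}\circ\alpha|_{\cA_x}$ is unital and completely positive, and it is within $2\e$ of $\alpha|_{\cA_x}$. So $\|1-\psi_x(g)^*\psi_x(g)\|\le4\e$ for each unitary $g$. Lemma \ref{mult} gives a homomorphism $\phi_x:\cA_x\to\cA_{B(x,r)}$ within $50\e$ of $\alpha|_{\cA_x}$. The algebras $\alpha(\cA_x)$ commute with each other, and so the family $\{\phi_x\}$ has defect at most $200\e$.

The commuting homomorphisms of Theorem \ref{family} define an endomorphism $\beta$ of $\cA$. It has $C\e$-tails at range $r$, and $\dist(\alpha,\beta)\le C\e$. Only the scalars commute with $\beta(\cA)$. For finite $\Omega$ this holds because an endomorphism of a full matrix algebra is onto, and in general it follows from Proposition \ref{commutant}. Proposition \ref{inverse} now completes the proof of a), and we fix $C_0$ accordingly.

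b) Set $\gamma=\beta^{-1}\beta'$. Then $\dist(\gamma,\id)\le(2C_0+1)\e$. Let $a\in\cA_x$ be a contraction, and let $X=B(x,5^kr)$. The contraction $b=E_X\beta'(a)$ is within $2(C_0\e)^{2^k}$ of $\beta'(a)$. By Lemma \ref{sites}b, $\beta^{-1}(b)$ is within $4|X|(C_0\e)^{2^k}$ of $\cA_{B(x,2\cdot5^kr)}$. Since $|X|\le C^{2^k}$, we see that $\gamma$ has $C\e$-tails at range $2r$. After decreasing $\e_0$ if necessary, we can apply Proposition \ref{path} with $2r$ in place of $r$.
\end{proof}

The linear dependence on $\e$ in a) cannot be improved, as one sees by coupling two distant qubits through an angle $\e$.

By an \emph{$(\e,r)$-chain} we mean a finite sequence of $(\e,r)$-QCAs in which consecutive terms are at distance at most $\e$. Part b) shows that the class of the rounding is constant along chains.

\begin{cor}\label{strict}
Let $\e\le\e_0$, and suppose that an $(\e,r)$-chain joins $\alpha$ to a strict QCA of range $r$. Then each $\e$-rounding of $\alpha$ is a limit, for $\dist$, of strict QCAs of increasing range. Thus, for $\e>0$, there is a strict QCA within $(C_0+1)\e$ of $\alpha$.
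\end{cor}

\begin{proof}
A strict QCA $\sigma$ of range $r$ is an $\e$-rounding of itself. So the rounding of $\alpha$ has the form $\sigma\gamma_1\cdots\gamma_n$, where each $\gamma_i$ is a limit of circuits. Approximate $\gamma_n$ first, then $\gamma_{n-1}$, and so on. At each stage the operators to which $\gamma_i$ is applied have supports of bounded size, so that Lemma \ref{sites}a controls the error.
\end{proof}

\section{Lattices and slowly decaying tails}

Let $\Omega=\bZ^d$, with the $\ell^\infty$ metric. By \emph{scale $j$} we mean the spin system whose sites are the dyadic cubes of side $2^j$. It is again a spin system over $\bZ^d$, with the same algebra $\cA$. Since our constants do not depend on the on-site dimensions, Theorem \ref{main} holds with $r=1$ at all scales, with the same constants.

For an automorphism $\alpha$, let $f_\alpha(j)$ be the least $\e$ for which $\alpha$ is an $(\e,1)$-QCA at scale $j$. We call $\alpha$ \emph{asymptotically local} if $f_\alpha(j)\to0$. We call it \emph{almost local} if $f_\alpha(j)=O(2^{-mj})$ for every $m$. By Lemma \ref{sites}b, the latter says exactly that the one-site tails of $\alpha$ and $\alpha^{-1}$ decay faster than every power. Almost local automorphisms form a group, and it contains all roundings at all scales.

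We will use once the following standard consequence of Lieb--Robinson bounds \cite{NSY}. If $\tau_t$ is generated by an interaction with all $|H|_m$ finite, then the $\tau_t$ are almost local, uniformly in $t\in[0,1]$.

\begin{thm}\label{class}
There is an $\e_d>0$, depending only on $d$, for which the following holds. Let $\alpha$ be asymptotically local, and choose $J$ with $f_\alpha(j)\le\e_d$ for all $j\ge J$. For $j\ge J$ let $\beta_j$ be an $f_\alpha(j)$-rounding of $\alpha$ at scale $j$.
\begin{enumerate}
\item[a)] The $\beta_j$ converge pointwise to $\alpha$, and they all lie in one class for $\sim$. This class $[\alpha]$ does not depend on the choices made.
\item[b)] If $\alpha$ is almost local, then $\alpha\sim\beta_J$.
\item[c)] Let $t\mapsto\alpha_t$, for $t\in[0,1]$, be continuous for $\dist$, and suppose that $\sup_tf_{\alpha_t}(j)\to0$. Then $[\alpha_t]$ is constant.
\item[d)] Almost local automorphisms $\alpha$ and $\alpha'$ satisfy $\alpha\sim\alpha'$ if and only if, for all large $j$, they are joined by an $(\e_d,1)$-chain at scale $j$.
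\end{enumerate}
\end{thm}

\begin{proof}
a) Each local operator is supported in at most $2^d$ cubes of scale $j$ once $j$ is large. So pointwise convergence follows from Lemma \ref{sites}a.

Set $\delta_j=f_\alpha(j)+f_\alpha(j+1)$. A cube of scale $j+1$ consists of $2^d$ cubes of scale $j$. By Lemma \ref{sites}, therefore, both $\beta_j$ and $\beta_{j+1}$ are $C\delta_j$-roundings of $\alpha$ at scale $j+1$. Choose $\e_d\le\e_0$ so small that $2C\e_d\le\e_0$. Then Theorem \ref{main}b gives $\beta_j\sim\beta_{j+1}$. It also shows that the choice of rounding does not affect the class.

b) Measured in the original lattice, the interaction $H^j$ that generates $\beta_j^{-1}\beta_{j+1}$ satisfies
\[
|H^j|_m\le C_m2^{(j+1)m}\delta_j .
\]
Run these evolutions in succession, the $j$-th one during a time interval of length $2^{J-j-1}$. This multiplies $H^j$ by $2^{j+1-J}$. The resulting norms still tend to $0$ as $j\to\infty$, because $\alpha$ is almost local. So we obtain an interaction on $[0,1]$. Its path passes through $\beta_J^{-1}\beta_j$ for every $j$. By a), and the argument at the end of the proof of Proposition \ref{path}, the path ends at $\beta_J^{-1}\alpha$.

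c) Choose one $J$ that serves for all $t$. By Lemma \ref{sites}a the path is continuous for the distance at scale $J$. So finitely many of its points form an $(\e_d,1)$-chain at that scale, joining any two given ones, and Theorem \ref{main}b applies.

d) Suppose that such chains exist. Taking $j$ large, we get $[\alpha]=[\alpha']$ from Theorem \ref{main}b, and then $\alpha\sim\alpha'$ from b). Conversely, let $\tau_t$ be a path that ends at $\alpha^{-1}\alpha'$ and is generated by an interaction. The automorphisms $\alpha\tau_t$ are almost local uniformly in $t$, and so they are $(\e_d,1)$-QCAs at all large scales. At each scale the path is Lipschitz for $\dist$, since $|H|_0<\infty$. This gives the chains.
\end{proof}

Thus every class of almost local automorphisms contains one with stretched-exponential tails. Allowing arbitrarily slow tails creates no new classes, and identifies no two old ones along paths as in c). Taking $\alpha'=\id$ in d), we obtain a converse to the Lieb--Robinson bounds in every dimension. An almost local automorphism is a Hamiltonian evolution exactly when, at all large scales, it can be deformed to the identity through approximate QCAs.

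\section{Appendix. Almost multiplicative maps}

For completeness we prove the perturbation lemma used above. Results of this kind, and the method of averaging a projection, are well known. See \cite{Chr,Joh}.

\begin{lem}\label{mult}
Let $\cB$ be a finite-dimensional C*-algebra, and let $\psi:\cB\to M_n(\mathbb C)$ be unital and completely positive. Suppose that
\[
\|1-\psi(g)^*\psi(g)\|\le\delta\le1/16
\]
for every unitary $g\in\cB$. Then there is a homomorphism $\pi:\cB\to M_n(\mathbb C)$ with $\|\pi-\psi\|\le12\delta$.
\end{lem}

\begin{proof}
By Stinespring's theorem, $\psi=V^*\sigma(\cdot)V$, where $\sigma$ is a finite-dimensional unital representation and $V$ is an isometry. Set $p=VV^*$. The hypothesis says that $\|(1-p)\sigma(g)p\|^2\le\delta$. Applying this to $g$ and to $g^*$, we get $\|[p,\sigma(g)]\|\le\sqrt\delta$.

The average $\bar p=\int\sigma(g)p\sigma(g)^*dg$ therefore commutes with $\sigma(\cB)$ and is within $\sqrt\delta$ of $p$. Its spectral projection $q$ for $[1/2,1]$ also commutes with $\sigma(\cB)$, and $\|q-p\|\le2\sqrt\delta<1$. In particular $q$ and $p$ have the same rank.

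Set $T=V^*qV$. Then $\|1-T\|=\|(1-q)V\|^2\le4\delta$. So $W=qVT^{-1/2}$ is an isometry onto the range of $q$, and $\pi=W^*\sigma(\cdot)W$ is a homomorphism. For a contraction $b\in\cB$ we have
\[
\psi(b)-T^{1/2}\pi(b)T^{1/2}=V^*(1-q)\sigma(b)(1-q)V ,
\]
which has norm at most $4\delta$. Since $0\le T\le1$ and $\|1-T^{1/2}\|\le4\delta$, it follows that $\|\psi(b)-\pi(b)\|\le12\delta$.
\end{proof}

\end{document}
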